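\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\title[The parabolic thin obstacle problem without convexity]{Regularity for the Fully Nonlinear Parabolic Thin Obstacle Problem without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove parabolic $C^{1,\alpha}$ estimates for the boundary and interior thin obstacle problems with an arbitrary uniformly elliptic operator. The operator need not be convex, symmetric or differentiable, its coefficients need only be continuous, the boundary condition may be oblique, and the obstacle need only be as regular as the solution. This extends results of Milakis--Silvestre, Fern\'andez-Real, Chatzigeorgiou and Hu--Tang for convex operators, and appears to be new even for elliptic equations. For convex operators we reach every exponent below the optimal elliptic one, and for convex rotationally invariant operators we obtain $C^{1,1/2}$ regularity.
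\end{abstract}

\maketitle

\section{Introduction}

This paper concerns viscosity solutions of the boundary obstacle problem
\begin{equation}\label{bdry}
\begin{cases}
F(D^2u,P)-u_t=f &\text{in } Q_1^+,\\
u\geq\varphi,\quad u_y+b\cdot D_xu\leq g &\text{on } Q_1^*,\\
u_y+b\cdot D_xu=g &\text{on } Q_1^*\cap\{u>\varphi\},
\end{cases}
\end{equation}
and of its interior counterpart
\begin{equation}\label{inter}
\begin{cases}
F(D^2u,P)-u_t\leq f &\text{in } Q_1,\\
F(D^2u,P)-u_t=f &\text{in } Q_1\setminus(Q_1^*\cap\{u=\varphi\}),\\
u\geq\varphi &\text{on } Q_1^*.
\end{cases}
\end{equation}
Here $P=(x,y,t)$, the obstacle lies on $Q_1^*=Q_1\cap\{y=0\}$, and $f$ is bounded and continuous. The operator $F$ is uniformly elliptic with constants $\lambda,\Lambda$ and has modulus of continuity $\omega$ in $P$; see \eqref{F}. In \eqref{inter} we set $b=0$ and $g=0$. Notation is collected in Section \ref{prelim}. Our main result is the following.

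\begin{thm}\label{main}
There is $\alpha_0\in(0,1)$, depending only on $n,\lambda,\Lambda$ and $\|b\|_{L^\infty}$, with the following property. Let $0<\alpha\leq\alpha_0$, $\varphi\in H^{1+\alpha}(\overline{Q}{}_1^*)$ and $b,g\in H^\alpha(\overline{Q}{}_1^*)$. If $u$ is a bounded viscosity solution of \eqref{bdry}, then
$$\|u\|_{H^{1+\alpha}(\overline{Q}{}_{1/2}^+)}\leq CK,\qquad K:=\|u\|_{L^\infty}+\|f\|_{L^\infty}+\|\varphi\|_{H^{1+\alpha}}+\|g\|_{H^\alpha},$$
and the boundary conditions hold pointwise. The constant $C$ depends only on $n,\lambda,\Lambda,\alpha,\omega$ and $\|b\|_{H^\alpha}$. Bounded viscosity solutions of \eqref{inter} satisfy the same estimate in $\overline{Q}{}_{1/2}^+$ and in $\overline{Q}{}_{1/2}^-$.
\end{thm}

No convexity or concavity of $F$ is assumed, so Isaacs operators are included. When $F$ is convex we can also identify the exponent. Let $\alpha_F\in(0,1)$ be the optimal exponent for the \emph{elliptic} problem, found by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR} and recalled in Subsection \ref{known}. Let $\bar M$ be the conjugate of the matrix $M$ by the reflection $y\mapsto-y$.

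\begin{thm}\label{sharp}
Let $F$ be convex and independent of $P$. Let $u$ be a bounded viscosity solution of \eqref{inter}, or of \eqref{bdry} with $b=0$ and $F(M)=F(\bar M)$.
\begin{enumerate}
\item[(i)] For every $0<\alpha<\alpha_F$, if $\varphi\in H^{1+\alpha}$ and $g\in H^\alpha$, then the estimate of Theorem \ref{main} holds with right-hand side $C(1+K)$, where $C=C(F,\alpha)$.
\item[(ii)] If $F$ is rotationally invariant, $f=0$, $g=0$, and $D^2\varphi$ and $\varphi_t$ are bounded, then $u\in H^{3/2}(\overline{Q}{}_{1/2}^+)$. For \eqref{inter}, also $u\in H^{3/2}(\overline{Q}{}_{1/2}^-)$.
\end{enumerate}
\end{thm}

The range in (i) cannot be enlarged in general, since even stationary solutions may fail to be $C^{1,\alpha_F}$ \cite[Theorem 1.7]{CFR}. We do not decide whether the endpoint is attained for all $1$-homogeneous $F$, as it is in the elliptic case. The exponent in (ii) is optimal already for the heat equation.

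Thin obstacle problems go back to Signorini's contact problem in elasticity, and they also describe semipermeable membranes and optimal stopping. With a non-convex operator they correspond to stopping a diffusion that is controlled by two competing players.

In the elliptic case, $C^{1,\alpha}$ regularity for linear equations is due to Caffarelli \cite{Caf}, and the optimal exponent $1/2$ for the Laplacian to Athanasopoulos and Caffarelli \cite{AC}. Milakis and Silvestre \cite{MS} treated convex fully nonlinear operators under a symmetry assumption, which Fern\'andez-Real \cite{FR} removed. For convex operators the free boundary was then studied in \cite{RS} and the optimal regularity in \cite{CFR}. Quasilinear equations in divergence form are considered in \cite{AM,DS}.

In the linear parabolic case, H\"older continuity of the gradient was proved by Athanasopoulos \cite{Ath} and Uraltseva \cite{U}, and optimal regularity for the heat equation in \cite{DGPT,ACM}. The first fully nonlinear result is due to Chatzigeorgiou \cite{Ch}. She obtained an $H^{1+\alpha}$ expansion, for a small $\alpha$, at free boundary points of \eqref{bdry} with $f,b,g=0$. There $F=F(M)$ is convex and $C^1$ with $F_{in}=0$ for $i<n$, the obstacle is in $H^{2+\beta}$, $u_t$ is assumed locally bounded above, and the constants depend on a separation between the lateral data and the obstacle. Hu and Tang \cite{HT} proved local estimates on both sides of the obstacle without symmetry, still for convex $F$. As far as we know, there is no earlier $C^{1,\alpha}$ result for general non-convex operators, elliptic or parabolic, and no sharp exponent in the fully nonlinear parabolic case.

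The proofs in \cite{MS,FR,Ch,HT} follow \cite{Caf} and rest on tangential semiconvexity. This property fails without convexity of $F$: the singular solutions of \cite{NV}, extended to be independent of $y$ and $t$ and lifted above the obstacle, are counterexamples. We use first order differences only. Their positive parts are subsolutions across the obstacle, which bounds $u_t$ and shows that blow-up limits are stationary. The key observation is then that a function which is nonnegative on the plane and small at the origin cannot have a tangential derivative close to its maximal slope almost everywhere. By the weak Harnack inequality, the tangential gradient therefore decays geometrically. This gives a Liouville theorem, and the estimates follow by compactness.

Several ingredients have precedents. The subsolution property of tangential derivatives is central to Uraltseva's method for divergence form equations \cite{U}, and Petrosyan and Zeller \cite{PZ} used time differences to bound $u_t$ for the heat equation. Blow-up arguments for the regularity of thin obstacle problems appear in \cite{AM,RuS,DS}, and our compactness scheme is that of Serra \cite{Se}. Lemma \ref{diff} is a comparison result for a transmission condition, of the kind proved in \cite{DFS}; its reduction to one variable is in the spirit of \cite{LS}.

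Section \ref{prelim} fixes the notation and puts \eqref{bdry} and \eqref{inter} in a common form. Section \ref{lip} contains the Lipschitz estimates in $x$ and $t$, and Section \ref{liou} the Liouville theorem. Theorems \ref{main} and \ref{sharp} are proved in Section \ref{reg}.

\section{Preliminaries}\label{prelim}

\subsection{Notations}
Let $n\geq2$, $X=(x,y)\in\R^{n-1}\times\R$ and $P=(X,t)$. We also write $P=(\xi,y)$ with $\xi=(x,t)$, and $|\xi|$ is the Euclidean norm. The parabolic distance is $p(P,P')=\max\{|X-X'|,|t-t'|^{1/2}\}$. We put $\|P\|=p(P,0)$, $rP=(rX,r^2t)$ and
$$Q_r(P_0)=B_r(X_0)\times(t_0-r^2,t_0],\qquad Q_r=Q_r(0),\qquad Q_\infty=\R^n\times(-\infty,0].$$
For a set $E$, let $E^\pm=E\cap\{\pm y>0\}$ and $E^*=E\cap\{y=0\}$. For a real number, $s^\pm=\max\{\pm s,0\}$. Throughout, $\Omega$ denotes $Q_r$ or $Q_\infty$, and neighborhoods, interiors and local extrema are relative to $\Omega$.

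The space $H^\alpha$ consists of the bounded functions that are $\alpha$-H\"older for $p$. A function $u$ is in $H^{1+\alpha}$ if $u,Du\in H^\alpha$ and $u$ is $\frac{1+\alpha}2$-H\"older in $t$. We write $\M^\pm$ for the Pucci operators with constants $\lambda,\Lambda$. The classes $\underline S$ and $\overline S$ consist of the continuous viscosity solutions of $\M^+(D^2w)-w_t\geq0$ and of $\M^-(D^2w)-w_t\leq0$ respectively, and $S=\underline S\cap\overline S$. Finally,
$$\A=\{a+\beta\cdot x+q_+y^++q_-y^-:\ a,q_\pm\in\R,\ \beta\in\R^{n-1}\}$$
is the space of continuous functions of $X$ that are affine on each side of the plane $\{y=0\}$.

\subsection{Problem set-up}
All operators satisfy $F(0,P)=0$ and, for symmetric $M$ and $N\geq0$,
\begin{equation}\label{F}
\begin{gathered}
\lambda\tr N\leq F(M+N,P)-F(M,P)\leq\Lambda\tr N,\\
|F(M,P)-F(M,P')|\leq\omega(p(P,P'))\|M\|,
\end{gathered}
\end{equation}
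where $\omega$ is nondecreasing and $\omega(0+)=0$. These conditions are preserved when $F$ is replaced by $c^{-1}F(cM,rP)$ with $c>0$ and $r\leq1$.

A \emph{test function} is a continuous function whose restrictions to $\{y\geq0\}$ and $\{y\leq0\}$ are smooth. On the plane we put
$$\partial_\pm\zeta=\lim_{s\downarrow0}\frac{\zeta(\xi,\pm s)-\zeta(\xi,0)}{s},\qquad J\zeta=\frac{\partial_+\zeta+\partial_-\zeta}2 .$$
Thus $J|y|=1$, and $J\zeta=0$ for smooth $\zeta$. We say that $Ju+b\cdot D_xu\geq g$ (resp.\ $\leq g$) at $P_0$ if every test function touching $u$ from above (resp.\ below) at $P_0$ satisfies this inequality at $P_0$. The conditions in \eqref{bdry} are understood in the same way, with smooth functions touching in $\{y\geq0\}$.

We shall study continuous solutions of the two-sided problem
\begin{equation}\label{two}
\begin{cases}
F^\pm(D^2u,P)-u_t=f &\text{in }\Omega^\pm,\\
u\geq\varphi,\quad Ju+b\cdot D_xu\leq g &\text{on }\Omega^*,\\
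Ju+b\cdot D_xu\geq g &\text{on }\Omega^*\cap\{u>\varphi\}.
\end{cases}
\end{equation}
The operators $F^+$ and $F^-$ may differ, $f$ is bounded and continuous on each side, and $\varphi$ is continuous or identically $-\infty$. The next two lemmas have obvious versions for touching from below.

\begin{lemma}\label{strict}
Let $\zeta$ be a test function, $P_0=(\xi_0,0)$ and $\eta,a>0$. For $N$ large, the function
$$\tilde\zeta=\zeta(\xi,0)+|\xi-\xi_0|^2+(\partial_+\zeta(P_0)+\eta)y^++(\partial_-\zeta(P_0)+\eta)y^--Ny^2$$
touches $\zeta$ strictly from above at $P_0$, and $\M^+(D^2\tilde\zeta)-\tilde\zeta_t\leq-a$ near $P_0$ off the plane. At $P_0$ we have $J\tilde\zeta=J\zeta+\eta$ and $D_x\tilde\zeta=D_x\zeta$.
\end{lemma}

\begin{proof}
Near $P_0$ we have $\tilde\zeta-\zeta\geq|\xi-\xi_0|^2+\eta|y|/2$. Off the plane $\M^+(D^2\tilde\zeta)-\tilde\zeta_t\leq C-2\lambda N$, with $C$ independent of $N$.
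\end{proof}

For continuous solutions of \eqref{two}, it is equivalent to ask that $\zeta$ touch only in a backward cylinder $Q_r(P_0)$. Indeed, if $\zeta$ touches $u$ from above in such a cylinder, then $u-\tilde\zeta-\eps/(t_0-t)$ has local maxima at points tending to $P_0$ as $\eps\to0$. These points lie on the plane when $a>\|f\|_{L^\infty}$, and we can pass to the limit in the boundary inequality. In particular, solutions may be restricted to $\{t\leq t_0\}$ and translated in time.

\begin{lemma}\label{touch}
Let $w$ be upper semicontinuous and locally bounded in $\Omega$, with $w\in\underline S(\Omega^\pm)$. Every neighborhood of a point $P_0\in\Omega^*$ contains a point $P_1\in\Omega^*$ with $w(P_1)\geq w(P_0)$ at which a test function touches $w$ from above.
\end{lemma}

\begin{proof}
Let $E=\Omega\cap\{|\xi-\xi_0|\leq\rho,\ |y|\leq\rho\}$ with $\rho$ small, and let $\zeta=A|\xi-\xi_0|^2+N(2\rho|y|-y^2)$. Choose $A\rho^2>\osc_Ew$, and then $N\geq A$ so large that $\M^+(D^2\zeta)-\zeta_t<0$ in $E^\pm$. The maximum of $w-\zeta$ over $E$ is attained at an interior point $P_1$, which must lie on the plane. Since $\zeta\geq0=\zeta(P_0)$, we get $w(P_1)\geq w(P_0)$.
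\end{proof}

\subsection{Reflection principle}
Part (c) below is the argument of \cite[Section 2.3]{Ch}.

\begin{lemma}\label{refl}
\begin{enumerate}
\item[(a)] The even extension of a solution of \eqref{bdry} solves \eqref{two}, with $f$ extended evenly, $F^+=F$ and $F^-(M,(\xi,y))=F(\bar M,(\xi,-y))$.
\item[(b)] A solution of \eqref{inter} solves \eqref{two} with $F^\pm=F$, $b=0$ and $g=0$.
\item[(c)] Let $G=G(M)$ be uniformly elliptic and $w\in C(\Omega)$. If $G(D^2w)-w_t\geq0$ in $\Omega^\pm$ and $Jw\geq0$ on $\Omega^*$, then $G(D^2w)-w_t\geq0$ in $\Omega$. The same holds with all inequalities reversed.
\item[(d)] If $w\in C(\Omega)\cap\underline S(\Omega^\pm)$ and $Jw\geq0$ on $\Omega^*\cap\{w>0\}$, then $w^+\in\underline S(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\zeta$ touches the even extension at a point of the plane, then both $\zeta(\xi,y)$ and $\zeta(\xi,-y)$ touch $u$ in $\{y\geq0\}$. Average the two resulting inequalities.

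(b) Suppose that $\zeta$ touches $u$ from below at $P_0\in Q_1^*$ and $J\zeta(P_0)>0$. Choose $s$ with $-\partial_-\zeta(P_0)<s<\partial_+\zeta(P_0)$. The smooth function $\zeta(\xi,0)+sy+Ny^2$ touches $u$ from below at $P_0$ for every $N$, which is impossible for a supersolution. Touching from above at points where $u>\varphi$ is symmetric.

(c) For $\eta>0$, no smooth $\zeta$ touches $w+\eta|y|$ from above on $\Omega^*$, because $J(\zeta-\eta|y|)<0$. So $w+\eta|y|$ is a subsolution in $\Omega$, and we let $\eta\to0$.

(d) A test function touching $w^+$ from above at a point where $w\leq0$ has a local minimum there, so $J\zeta\geq0$. Hence (c) applies to $w^+$ with $G=\M^+$.
\end{proof}

\subsection{Known estimates}\label{known}
We use the following standard facts; see \cite{W1,W2,CKS,IS} for (K1)--(K5) and \cite{CC} for (K6). The exponent $\alpha_1\in(0,1)$ and the constants depend only on $n,\lambda,\Lambda$, unless stated otherwise.
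\begin{enumerate}
\item[(K1)] If $\M^-(D^2w)-w_t\leq a$ and $\M^+(D^2w)-w_t\geq-a$ in $Q_1$, then $\|w\|_{H^{\alpha_1}(\overline Q_{1/2})}\leq C(\|w\|_{L^\infty}+a)$.
\item[(K2)] If $0\leq w\in\underline S(Q_{3/4})$, then $\sup_{Q_{1/2}}w\leq C\big(\int_{Q_{3/4}}w^{1/4}\big)^4$.
\item[(K3)] If $u$ and $v$ are continuous and $F(D^2u)-u_t\geq0\geq F(D^2v)-v_t$, then $u-v\in\underline S$.
\item[(K4)] If $F(D^2u)-u_t=0$ in $Q_1$, then $Du$ and $u_t$ are continuous, and $|Du|+|u_t|\leq C\|u\|_{L^\infty}$ in $Q_{1/2}$. If $F$ is convex, $u$ is a classical solution.
\item[(K5)] If $F(D^2u,P)-u_t=f$ in $Q_1$ and $0<\alpha\leq\alpha_1$, then $\|u\|_{H^{1+\alpha}(\overline Q_{1/2})}\leq C(\|u\|_{L^\infty}+\|f\|_{L^\infty})$, with $C$ depending also on $\alpha$ and $\omega$. If $F$ is convex and independent of $P$, this holds for every $\alpha<1$.
\item[(K6)] If $0\leq z\in\overline S(B_{3r})$ is independent of $t$ and $|\{z\geq m\}\cap B_{2r}|\geq\mu|B_{2r}|$, then $z\geq cm$ in $B_{2r}$, with $c>0$ depending also on $\mu$.
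\end{enumerate}

For convex $F=F(M)$, the limit $F_\infty(M)=\lim_{c\to\infty}c^{-1}F(cM)$ exists locally uniformly and is convex and positively $1$-homogeneous. The exponent $1+\alpha_F$ is the least homogeneity of the two-dimensional blow-up profiles of $F_\infty$ at regular free boundary points, so $\alpha_F=\alpha_{F_\infty}$. The following results, \cite[Theorems 1.4 and 1.5]{CFR}, are needed only for Theorem \ref{sharp}.
\begin{enumerate}
\item[(K7)] If $G$ is convex and positively $1$-homogeneous, then stationary solutions of \eqref{inter} with operator $G$, $f=0$ and $\varphi=0$ satisfy $\|v\|_{C^{1,\alpha_G}(B_{1/2}^\pm)}\leq C(G)\|v\|_{L^\infty(B_1)}$.
\item[(K8)] If $F$ is convex and rotationally invariant, then $\alpha_F\geq1/2$, with equality only if $\{F\leq0\}=\{\tr\leq0\}$.
\end{enumerate}

\section{Lipschitz properties}\label{lip}

In this section and the next, $F^\pm$ are independent of $P$. We consider the model equations
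\begin{equation}\label{model}
F^\pm(D^2u)-u_t=0\quad\text{in }\Omega^\pm,
\end{equation}
together with one of the following conditions on $\Omega^*$:
\begin{enumerate}
\item[(O)] $u\geq\varphi$, $Ju\leq0$, and $Ju\geq0$ where $u>\varphi$;
\item[(T)] $Ju=0$, which is (O) with $\varphi\equiv-\infty$;
\item[(Z)] $u=0$.
\end{enumerate}
We begin with differences of solutions. Semicontinuous functions are allowed because they occur in Section \ref{reg}.

\begin{lemma}\label{diff}
Let $u$ and $-v$ be upper semicontinuous and locally bounded in $\Omega$, and continuous in $\Omega^\pm$. Assume that $F^\pm(D^2u)-u_t\geq0\geq F^\pm(D^2v)-v_t$ in $\Omega^\pm$, and that
$$Ju\geq0\ \text{ on }\Omega^*\cap\{u>\varphi\},\qquad v\geq\varphi\ \text{ and }\ Jv\leq0\ \text{ on }\Omega^*.$$
Then $J(u-v)\geq0$ on $\Omega^*\cap\{u>v\}$. If $u$ and $v$ are continuous, then $(u-v)^+\in\underline S(\Omega)$.
\end{lemma}

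\begin{proof}
The last assertion follows from the first, (K3) and Lemma \ref{refl}(d). Suppose that the first fails at $P_0=(\xi_0,0)$. By Lemma \ref{strict}, there are a compact neighborhood $E$ of $P_0$ and a test function
$$\zeta=\zeta_0(\xi)+q_+y^++q_-y^--Ny^2,\qquad q_++q_-<0,$$
such that $u-v-\zeta$ has a strict maximum over $E$ at $P_0$, and $\M^+(D^2\zeta)-\zeta_t<0$ in $E^\pm$.

\emph{Step 1.} Let $(\xi_\eps,\xi'_\eps,y_\eps)$ maximize
$$\Phi(\xi,\xi',y)=u(\xi,y)-v(\xi',y)-\zeta(\xi,y)-\eps^{-1}|\xi-\xi'|^2$$
over $(\xi,y),(\xi',y)\in E$. As $\eps\to0$, both points tend to $P_0$, and $u(\xi_\eps,y_\eps)\to u(P_0)>v(P_0)\geq\varphi(\xi_0)$; see \cite[Section 3]{CIL}. Fix $\eps$ so small that both points are interior to $E$ and $u(\xi_\eps,y_\eps)>\varphi(\xi_\eps)$.

If $y_\eps\neq0$, then $u(\xi,y)-v(\xi-\xi_\eps+\xi'_\eps,y)-\zeta(\xi,y)$ has a maximum at $(\xi_\eps,y_\eps)$ in a backward cylinder. This contradicts (K3). Hence $y_\eps=0$.

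\emph{Step 2.} Let $\Gamma,\Gamma'$ be small closed balls about $\xi_\eps,\xi'_\eps$, intersected with $\{t\leq0\}$. By Taylor's formula there are affine functions $l,l'$ such that, for all large $A$, the polynomials $\pi=l+A|\xi-\xi_\eps|^2$ and $\pi'=l'-A|\xi'-\xi'_\eps|^2$ satisfy
$$\zeta_0(\xi)+\eps^{-1}|\xi-\xi'|^2\leq\pi(\xi)-\pi'(\xi')\quad\text{on }\Gamma\times\Gamma',$$
with equality at $(\xi_\eps,\xi_\eps')$. For small $|y|$ define
$$U(y)=\max_{\xi\in\Gamma}\big(u(\xi,y)-\pi(\xi)\big),\qquad V(y)=\min_{\xi'\in\Gamma'}\big(v(\xi',y)-\pi'(\xi')\big).$$
Since $u$ and $v$ are bounded on $E$, we can fix $A$ so that these extrema are attained at interior points for all small $|y|$. By construction, $U(y)-V(y)\leq\max\Phi+q_+y^++q_-y^-$. Evaluating at $(\xi_\eps,\xi'_\eps)$ gives the reverse inequality at $y=0$. Therefore $U(0)$ and $V(0)$ are attained at $\xi_\eps$ and $\xi'_\eps$, and
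\begin{equation}\label{UV}
\big(U(y)-U(0)\big)-\big(V(y)-V(0)\big)\leq q_+y^++q_-y^-.
\end{equation}

\emph{Step 3.} If a smooth $\chi(y)$ touches $U$ from above at $y_1\neq0$, then $\pi+\chi$ touches $u$ from above at a point off the plane. The inequality for $u$ gives $\chi''(y_1)\geq-C$, with $C$ independent of $y_1$ and $\chi$. So $U$ is semiconvex on each side of $0$. It is also upper semicontinuous at $0$, and hence the one-sided derivatives $\partial_\pm U$ at $0$ exist in $[-\infty,\infty)$.

For any real $s_\pm>\partial_\pm U$, the test function $\pi+U(0)+s_+y^++s_-y^-$ touches $u$ from above at $(\xi_\eps,0)$, where $u>\varphi$. Thus $s_++s_-\geq0$. It follows that $\partial_\pm U$ are finite and $\partial_+U+\partial_-U\geq0$. In the same way $\partial_\pm V$ are finite and $\partial_+V+\partial_-V\leq0$. By \eqref{UV}, $\partial_\pm U-\partial_\pm V\leq q_\pm$. Adding these two inequalities gives $q_++q_-\geq0$, a contradiction.
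\end{proof}

\begin{prop}\label{lipschitz}
Let $u\in C(Q_1)$ be a bounded solution of \eqref{model} with (O), (T) or (Z). Let $e$ be a unit vector in the $x$ variables, or the positive time direction. In case (O) let $\varphi$ be $L$-Lipschitz in the direction $e$, and in the other cases put $L=0$. Then
$$|u(P)-u(P-he)|\leq C\big(\|u\|_{L^\infty(Q_1)}+L\big)h\qquad\text{for }P\in Q_{1/2},\ 0<h<\tfrac1{16},$$
where $C=C(n,\lambda,\Lambda)$.
\end{prop}

\begin{proof}
Let $u_h=u(\cdot-he)$. In cases (O) and (T), apply Lemma \ref{diff} to the pair $(u,u_h+Lh)$ with obstacle $\varphi$, and to the pair $(u_h,u+Lh)$ with obstacle $\varphi(\cdot-he)$. In case (Z), apply (K3) and Lemma \ref{refl}(d) to $\pm(u-u_h)$. In all cases,
$$z:=\big(h^{-1}|u-u_h|-L\big)^+\in\underline S(Q_{3/4}).$$
Translation in the direction $e$ preserves $y$. So (K4), rescaled to cylinders of radius $|y|/8$, gives $z\leq C\|u\|_{L^\infty}\,y^{-2}$ in $Q_{3/4}^\pm$. Since $|y|^{-1/2}$ is integrable, (K2) gives $z\leq C\|u\|_{L^\infty}$ in $Q_{1/2}$.
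\end{proof}

In particular $u_t$ is locally bounded whenever $\varphi_t$ is, so the hypothesis on $u_t$ in \cite{Ch} always holds.

\section{A Liouville theorem}\label{liou}

In this section $\varphi=0$ in (O). The following lemma replaces the semiconvexity estimate.

\begin{lemma}\label{decay}
There is $\theta=\theta(n,\lambda,\Lambda)\in(0,1)$ with the following property. Let $v\in C(B_4)$ be a stationary solution of \eqref{model} with (O). If $|D_xv|\leq1$ in $B_4^\pm$ and $v(0)\leq1/4$, then $|D_xv|\leq1-\theta$ in $B_2^\pm$.
\end{lemma}

\begin{proof}
By continuity, $v$ is $1$-Lipschitz in $x$ on the plane as well. Fix a tangential unit vector $e$, and for $0<h\leq1$ put $w_h=(v-v(\cdot-he))/h$ in $B_3$. Then $|w_h|\leq1$. Moreover $w_h\in S(B_3^\pm)$ by (K3), and $w_h^+\in\underline S(B_3)$ by Lemma \ref{diff}.

\emph{Step 1: the difference of step one.} Since $v\geq0$ on the plane,
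$$w_1(x,0)\leq v(x,0)\leq v(0)+|x|\leq\tfrac12\qquad\text{for }|x|\leq\tfrac14.$$
Let $\tilde w=(w_1-\frac12)^+$ in $B_{1/4}^+$ and $\tilde w=0$ in the rest of $B_{1/4}$. This function is continuous, and it belongs to $\underline S(B_{1/4})$ because it is nonnegative and vanishes for $y\leq0$. The supersolution $\frac12-\tilde w$ is nonnegative and equals $\frac12$ on $B_{1/6}^-$. By (K6) there is $c_1=c_1(n,\lambda,\Lambda)\in(0,\frac12]$ such that
\begin{equation}\label{w1}
w_1\leq1-c_1\quad\text{in }B_{1/6}^+.
\end{equation}

\emph{Step 2: small steps.} Let $h=1/m$ with $m$ a positive integer. Then
$$w_1=\frac1m\sum_{j=0}^{m-1}w_h(\cdot-jhe).$$
By \eqref{w1}, for some $j$ the mean of $1-w_h$ over $E=B_{1/6}^+-jhe\subset B_2$ is at least $c_1$. As $0\leq1-w_h\leq2$, this implies
$$|\{1-w_h\geq c_1/2\}\cap E|\geq\tfrac{c_1}4|B_{1/6}^+|.$$
On this set also $1-w_h^+\geq c_1/2$. Applying (K6) to $1-w_h^+\in\overline S(B_3)$, we get $w_h\leq1-\theta$ in $B_2$, with $\theta$ independent of $m$ and $e$. Letting $m\to\infty$ gives $\partial_ev\leq1-\theta$ in $B_2^\pm$ for every $e$.
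\end{proof}

Fix $\alpha_2=\alpha_2(n,\lambda,\Lambda)\in(0,\alpha_1)$ such that $2^{\alpha_2}(1-\theta)<1$.

\begin{prop}\label{liouville}
Let $v\in C(Q_\infty)$ solve \eqref{model} with (O), (T) or (Z). Suppose that $0<\alpha<1$ and $\|v\|_{L^\infty(Q_R)}\leq C_0R^{1+\alpha}$ for all $R\geq1$. Then $v$ is independent of $t$. Moreover, $v\in\A$ if either
\begin{enumerate}
\item[(a)] $\alpha\leq\alpha_2$, or
\item[(b)] $F^+=F^-=G$ is convex and positively $1$-homogeneous, and $\alpha<\alpha_G$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{lipschitz} to $R^{-1-\alpha}v(RP)$. In $Q_{R/2}$, the Lipschitz constant of $v$ in $t$ is at most $CR^{\alpha-1}$, and its Lipschitz constant in $x$ is at most $CR^\alpha$. Letting $R\to\infty$ shows that $v=v(X)$. Furthermore,
\begin{equation}\label{growth}
m(R):=\sup_{B_R^+\cup B_R^-}|D_xv|\leq CR^\alpha\qquad\text{for }R\geq1.
\end{equation}

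It suffices to prove that $v=\beta\cdot x+\chi(y)$. Indeed, \eqref{model} then gives $\chi''=0$ in the viscosity sense on each half-line, so $v\in\A$. For a tangential vector $\tau$ put $w=v(\cdot+\tau)-v$. By \eqref{growth}, $|w|\leq C_\tau R^\alpha$ in $B_R$.

\emph{Condition (Z).} Here $w\in S$ in each half-space and $w=0$ on the plane. The usual exterior sphere barrier gives $|w|\leq C_\tau R^{\alpha-1}|y|$ in $B_{R/2}$. Hence $w=0$, and $v$ is independent of $x$.

\emph{Condition (T), case (a).} Adding constants preserves (T). So Lemma \ref{diff} gives $(\pm w-c)^+\in\underline S(\R^n)$ for every constant $c$, and therefore $w\in S(\R^n)$. By (K1), $[w]_{C^{\alpha_1}(B_{R/2})}\leq C_\tau R^{\alpha-\alpha_1}\to0$. Thus $w$ is a constant. This constant is additive and continuous in $\tau$, hence of the form $\beta\cdot\tau$.

\emph{Condition (O), case (a).} Suppose that $m(R_0)>0$ for some $R_0$. As $m$ is nondecreasing, $v(0)\leq Rm(R)/16$ for all large $R$. For such $R$, Lemma \ref{decay} applies to $4v(RX/4)/(Rm(R))$ and gives
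$$m(R/2)\leq(1-\theta)m(R).$$
So $m(2^kR_1)\geq(1-\theta)^{-k}m(R_1)>0$ for some $R_1$ and all $k$. This contradicts \eqref{growth}, because $2^\alpha(1-\theta)<1$. Hence $D_xv=0$.

\emph{Case (b).} Under (T), Lemma \ref{refl}(c) shows that $G(D^2v)=0$ in $\R^n$. Then (K5), with an exponent in $(\alpha,1)$, shows after rescaling that $Dv$ is constant. Under (O), Lemma \ref{refl}(c) shows that $v$ is a global stationary solution of \eqref{inter} with zero obstacle. Then (K7) gives $[Dv]_{C^{\alpha_G}(B_{R/2}^\pm)}\leq CR^{\alpha-\alpha_G}\to0$, so $v\in\A$.
\end{proof}

\section{Regularity of the solution}\label{reg}

Given $b_0\geq0$, put $\lambda'=\lambda(1+b_0)^{-2}$, $\Lambda'=\Lambda(1+b_0)^2$ and
$$\alpha_0=\min\{\alpha_1(n,\lambda,\Lambda),\ \alpha_2(n,\lambda',\Lambda')\}.$$
We treat \eqref{two} in two settings at once:
\begin{enumerate}
\item[(I)] $F^\pm$ satisfy \eqref{F}, $|b|\leq b_0$, and $0<\alpha\leq\alpha_0$;
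\item[(II)] $F^+=F^-=c^{-1}F(c\,\cdot)$ for a fixed convex $F=F(M)$ and some $c\geq1$, $b=0$, and $0<\alpha<\alpha_F$.
\end{enumerate}
Constants may depend on $n,\lambda,\Lambda,\omega,b_0,\alpha$ in setting (I), and on $F,\alpha$ in setting (II).

\begin{prop}\label{point}
In either setting there are $\eps,C>0$ with the following property. Let $u$ solve \eqref{two} in $Q_1$ with $|u|\leq1$ and $|f|\leq1$. Suppose that, for some affine function $\ell_0(x)$,
$$|\varphi-\ell_0|\leq\|P\|^{1+\alpha},\qquad|g-g(0)|\leq\|P\|^\alpha,\qquad|b-b(0)|\leq\eps\|P\|^\alpha\quad\text{on }Q_1^*.$$
Then there is $L\in\A$, with coefficients bounded by $C$, such that $|u-L|\leq C\|P\|^{1+\alpha}$ in $Q_1$.
\end{prop}

\begin{proof}
Put
$$E(r)=r^{-1-\alpha}\min_{L\in\A}\|u-L\|_{L^\infty(Q_r)},$$
and let $L_r$ be a minimizer. For $L\in\A$ we have $|L(0)|+r\|DL\|_{L^\infty}\leq C\|L\|_{L^\infty(Q_r)}$. So if $E\leq\Theta$ on $[r,2r]$, then
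\begin{equation}\label{tele}
|(L_r-L_s)(0)|+r\|D(L_r-L_s)\|_{L^\infty}\leq C\Theta r^{1+\alpha}\qquad\text{for }r\leq s\leq2r.
\end{equation}
It is enough to prove that $E\leq C$ on $(0,1]$. The conclusion then follows with $L=\lim_{j\to\infty}L_{2^{-j}}$, by summing \eqref{tele}.

Suppose that no $\eps$ and $C$ work. Then there are solutions $u_k$, with $\eps=1/k$, and radii $\rho_k$ such that $E_k(\rho_k)\geq k$. The data $F^\pm,f,\varphi,b,g$ also depend on $k$, but we omit this index. We pass to subsequences freely.

\emph{Step 1: rescaling.} Let $\Theta_k=\sup_{[\rho_k,1]}E_k\in[k,\infty)$, and choose $r_k\in[\rho_k,1]$ with $E_k(r_k)\geq\Theta_k/2$. Since $E_k(r)\leq r^{-1-\alpha}$, we have $r_k\to0$. Let $L_k$ be the minimizer for $u_k$ at radius $r_k$, and set
$$v_k(P)=\frac{(u_k-L_k)(r_kP)}{\Theta_kr_k^{1+\alpha}}.$$
Summing \eqref{tele} over dyadic radii above $r_k$, we obtain $\|DL_k\|_{L^\infty}\leq C\Theta_k$ and
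\begin{equation}\label{vk}
\|v_k\|_{L^\infty(Q_R)}\leq CR^{1+\alpha}\quad(1\leq R\leq1/r_k),\qquad\min_{L\in\A}\|v_k-L\|_{L^\infty(Q_1)}\geq\tfrac12 .
\end{equation}
With $c_k=\Theta_kr_k^{\alpha-1}\to\infty$, the function $v_k$ solves \eqref{two} in $Q_{1/r_k}$ with the data
\begin{gather*}
F_k^\pm(M,P)=c_k^{-1}F^\pm(c_kM,r_kP),\qquad f_k=c_k^{-1}f(r_kP),\qquad b_k=b(r_kP),\\
\varphi_k=\frac{(\varphi-L_k)(r_kP)}{\Theta_kr_k^{1+\alpha}},\qquad g_k=\frac{(g-JL_k-b\cdot D_xL_k)(r_kP)}{\Theta_kr_k^\alpha}.
\end{gather*}

\emph{Step 2: limits of the data.} We have $f_k\to0$, and $b_k\to\hat b$ locally uniformly, where $\hat b$ is a constant vector with $|\hat b|\leq b_0$. By \eqref{F}, $F_k^\pm$ converge locally uniformly to uniformly elliptic operators $\hat F^\pm$ independent of $P$. In setting (II), $\hat F^\pm=F_\infty$ and $\hat b=0$. Since
$$|g_k-g_k(0)|\leq(\Theta_k^{-1}+C/k)\|P\|^\alpha,$$
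we may assume that $g_k\to\gamma$ locally uniformly, where $\gamma\in[-\infty,\infty]$ is a constant.

Next, $|\varphi_k-\ell_k|\leq\Theta_k^{-1}\|P\|^{1+\alpha}$ for some affine functions $\ell_k(x)$. As $\varphi_k\leq v_k$, the $\ell_k$ are bounded above on each compact set, uniformly in $k$. If $\ell_k(0)$ stays bounded, then so does $D\ell_k$. If $\ell_k(0)\to-\infty$, then $\ell_k(x)=\frac12(\ell_k(0)+\ell_k(2x))\to-\infty$ locally uniformly. Thus $\varphi_k\to\ell$ locally uniformly, where $\ell$ is either affine in $x$ or identically $-\infty$.

\emph{Step 3: limits of the solutions.} By (K1), we may assume that $v_k$ converges locally uniformly in $Q_\infty^\pm$ to a solution of \eqref{model} with operators $\hat F^\pm$. Let $\overline v$ and $\underline v$ be the upper and lower half-relaxed limits of $v_k$ in $Q_\infty$; see \cite[Section 6]{CIL}. They are locally bounded, and they coincide off the plane.

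Let $\zeta$ touch $\overline v$ from above at $P_0\in Q_\infty^*$, and take $\tilde\zeta$ from Lemma \ref{strict} with $a=1$. Along a subsequence, $v_k-\tilde\zeta$ has local maxima at points $P_k\to P_0$ with $v_k(P_k)\to\overline v(P_0)$. Since $|f_k|<1$, these points lie on the plane. If $\overline v(P_0)>\ell(P_0)$, then $v_k(P_k)>\varphi_k(P_k)$ for large $k$. Letting $k\to\infty$ and then $\eta\to0$ gives
\begin{equation}\label{sub}
J\zeta+\hat b\cdot D_x\zeta\geq\gamma\quad\text{at }P_0,\qquad\text{provided }\overline v(P_0)>\ell(P_0).
\end{equation}
In the same way, if $\zeta$ touches $\underline v$ from below at $P_0\in Q_\infty^*$, then
\begin{equation}\label{super}
J\zeta+\hat b\cdot D_x\zeta\leq\gamma\quad\text{at }P_0,\qquad\text{and}\quad\underline v(P_0)\geq\ell(P_0).
\end{equation}
By Lemma \ref{touch}, every $P_0\in Q_\infty^*$ is a limit of such touching points at which $\underline v\leq\underline v(P_0)$. So \eqref{super} shows that $\gamma>-\infty$ and that $\underline v\geq\ell$ on all of $Q_\infty^*$.

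\emph{Step 4: the case $\gamma=+\infty$.} By \eqref{sub}, no test function touches $\overline v$ from above at a point of the plane where $\overline v>\ell$. Lemma \ref{touch} then gives $\overline v\leq\ell$ on the plane. Hence $\ell$ is affine and $\overline v=\underline v=:v$ everywhere. The function $v-\ell$ is continuous and satisfies (Z), so $v\in\A$ by Proposition \ref{liouville}.

\emph{Step 5: the case of finite $\gamma$.} Put $\ell'=\ell$ if $\ell$ is affine, and $\ell'=0$ otherwise. Apply to both $\overline v$ and $\underline v$ the transformation
$$v\longmapsto\big(v-\ell'-(\gamma-\hat b\cdot D\ell')|y|\big)(x+\hat b|y|,y,t).$$
It preserves test functions, the space $\A$ and the growth bound in \eqref{vk}. It turns $Jv+\hat b\cdot D_xv-\gamma$ into $Jv$. On each side of the plane the change of variables is linear, and both it and its inverse have norm at most $1+b_0$. So the new operators have ellipticity constants $\lambda',\Lambda'$, and in setting (II) they are still $F_\infty$. We keep the names $\overline v,\underline v$. By Step 3, this pair satisfies the hypotheses of Lemma \ref{diff} with $\varphi=0$ or $\varphi\equiv-\infty$.

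We claim that $w=\overline v-\underline v$ vanishes. It is nonnegative, upper semicontinuous and zero off the plane. Suppose that $w(\xi_0,0)>0$, and maximize $w-A|\xi-\xi_0|^2+|y|$ over
$$Q_\infty\cap\{|\xi-\xi_0|\leq1,\ |y|\leq w(\xi_0,0)/2\}.$$
For large $A$ the maximum is attained at an interior point of the plane where $w>0$. There $w$ is touched from above by a test function with $J\zeta=-1$, contrary to Lemma \ref{diff}. Thus $\overline v=\underline v$ is a continuous solution of \eqref{model} with (O) or (T). It belongs to $\A$ by Proposition \ref{liouville}.

In both cases the half-relaxed limits coincide, so $v_k$ converges locally uniformly in $Q_\infty$, and its limit belongs to $\A$. This contradicts \eqref{vk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Theorem \ref{sharp}(i)]
By Lemma \ref{refl}, we may assume that $u$ solves \eqref{two}. For Theorem \ref{main} we use setting (I), with $b_0=\|b\|_{L^\infty}$ and $K'=K$. For Theorem \ref{sharp}(i) we use setting (II), with $K'=1+K$.

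Choose $r_0\leq1/2$ such that $[b]_{H^\alpha}r_0^\alpha\leq\eps$. For $P'\in\overline{Q}{}_{1/2}^*$, Proposition \ref{point} applies to $u(P'+r_0P)/(C_1K')$, where $C_1\geq1$ is a dimensional constant. In setting (II) the rescaled operator has $c=C_1K'/r_0^2\geq1$, as required. We obtain $L_{P'}\in\A$, with coefficients bounded by $CK'$, such that
\begin{equation}\label{plane}
|u-L_{P'}|\leq CK'p(\cdot,P')^{1+\alpha}\qquad\text{in }Q_1\cap\{t\leq t'\}.
\end{equation}
Outside $Q_{r_0}(P')$ this inequality is trivial.

Now let $P=(\xi,d)\in\overline Q_{1/2}$ with $d>0$, and put $P'=(\xi,0)$. Apply (K5) to $u-L_{P'}$ in $Q_{d/2}(P)$, where $L_{P'}$ is affine and $|u-L_{P'}|\leq CK'd^{1+\alpha}$. This gives an affine function $l(X)$ with $|l(P)|+d|Dl|\leq CK'd^{1+\alpha}$ and
$$|u-L_{P'}-l|\leq CK'r^{1+\alpha}\quad\text{in }Q_r(P)\qquad\text{for }r\leq d/4.$$
For $d/4\leq r\leq1/4$ the same bound follows from \eqref{plane}. Hence for every $P\in\overline{Q}{}_{1/2}^+$ there is an affine function $R_P(X)$, with coefficients bounded by $CK'$, such that
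$$|u-R_P|\leq CK'r^{1+\alpha}\quad\text{in }Q_r(P)\cap\{y\geq0\}\qquad\text{for }r\leq1/4.$$
If $t_1\leq t_2$ and $r=p(P_1,P_2)\leq1/8$, then $Q_r(P_1)\subset Q_{2r}(P_2)$. Comparing $R_{P_1}$ with $R_{P_2}$ on $Q_r(P_1)\cap\{y\geq0\}$ yields the $H^{1+\alpha}$ estimate. The lower side is identical, and by covering the estimate holds in every smaller cylinder $Q_r$, $r<1$.

It remains to check the conditions on the plane pointwise. Let $P_0\in Q_1^*$ and $q_\pm<\partial_\pm u(P_0)$. Near $P_0$ we have $u\geq u(\xi,0)+q_+y^++q_-y^-$. There are points arbitrarily close to $P_0$ at which a paraboloid $\pi(\xi)$ touches $u(\cdot,0)$ from below. Testing with $\pi+q_+y^++q_-y^-$ gives $\frac12(q_++q_-)+b\cdot D_xu\leq g$ at these points. In the limit, $Ju+b\cdot D_xu\leq g$ at $P_0$ in the classical sense. The reverse inequality where $u>\varphi$ is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
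The assumptions imply $\varphi\in H^{3/2}$, so if $\alpha_F>1/2$ we apply (i) with $\alpha=1/2$. Otherwise (K8) gives $\{F\leq0\}=\{\tr\leq0\}$. Then $F$ vanishes on trace-free matrices, and ellipticity gives $|F(M)|\geq\lambda|\tr M|$.

As before we regard $u$ as a solution of \eqref{two}. By Proposition \ref{lipschitz} and a covering argument, $u_t$ is bounded in $Q_{7/8}^\pm$. The solution is classical off the plane, so $|\Delta u|\leq|u_t|/\lambda$ is bounded there too. Thus the even and odd parts of $u$ in $y$ solve the heat equation in $Q_{7/8}^+$ with bounded right-hand sides. The odd part vanishes on the plane, so it is locally in $H^{1+\beta}$ up to the plane for every $\beta<1$.

The even part is in $H^{1+\alpha}$ for some $\alpha>0$ by the preceding proof, and its normal derivative on the plane is $Ju$. It therefore satisfies the Signorini conditions pointwise, and it is a weak solution of the Signorini problem for the heat equation. By \cite[Sections 3 and 9]{DGPT}, such solutions are locally in $H^{3/2}$ up to the plane whenever the right-hand side, $D^2\varphi$ and $\varphi_t$ are bounded. Adding the two parts completes the proof.
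\end{proof}

\end{document}
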